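\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{\bf Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\zb}{{\bar z}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
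\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Global duality and quantization]{Willmore surfaces in spheres via loop groups: global duality and quantization of the energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}

{\small
A harmonic map into a non-compact symmetric space has a dual harmonic map into the compact dual space. The converse was known only near a base point. We give a global converse.

We first construct a real analytic function which determines the maximal domain of the non-compact dual and relates the two energy densities (Theorem \ref{A}). We then divide all semisimple symmetric spaces, inner or not, into three classes, according to whether the singular set after a generic dressing may contain curves, is discrete, or is empty (Theorem \ref{B}).

The target of the conformal Gauss map lies in the last class. For potentials of Willmore surfaces the singular set is discrete even without dressing, and the surface extends across it as a branched immersion (Theorem \ref{C}). For closed surfaces with trivial monodromy the Willmore energy is a multiple of $4\pi$ (Theorem \ref{D}). This proves a conjecture of Ma, Wang and Wang on Willmore two-spheres in every codimension.}

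\vspace{2mm}
{\bf Keywords:} Willmore surface; duality theorem; Iwasawa decomposition; tau function; energy quantization.

{\bf MSC(2020):} 53A31, 53C43, 58E20, 22E67

\tableofcontents

\section{Introduction}

\subsection{Motivation and outline}
The DPW method \cite{DPW} produces harmonic maps into a symmetric space $G/K$ from holomorphic data by an Iwasawa decomposition. For non-compact $G$ this decomposition is not global. This affects Willmore surfaces in $S^{n+2}$, whose conformal Gauss maps are harmonic maps into $SO^+(1,n+3)/SO^+(1,3)\times SO(n)$.

Dorfmeister and Wang \cite[Theorem 1.1]{DW1} proved that a harmonic map $f$ from a simply connected surface into a non-compact inner symmetric space has a compact dual $h$ with the same normalized potential. Starting from $h$, they recover $f$ only near the base point, and they ask for a global understanding of this correspondence. Their later paper \cite{DW2} also treats maps with trivial monodromy. The converse remains local there, and an example is recalled in which it breaks down along a circle. For $SU(1,1)$ such breakdowns were analysed in \cite{BRS}. Three questions arise.
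\begin{enumerate}
\item What is the maximal domain of $f$?
\item For which $G/K$ can the singularities be removed by a small change of the data?
\item Do the potentials of Willmore surfaces produce globally defined surfaces?
\end{enumerate}

We answer these questions and then turn to the values of the Willmore functional. For Willmore two-spheres in $S^3$ and $S^4$ they are multiples of $4\pi$ \cite{Br,Mo}; see \cite{LN,MR,Mar} for branched surfaces in these dimensions. Burstall observed that the energy densities of $f$ and $h$ differ by an exact form. As explained in \cite{MWW}, this and \cite{BR} give multiples of $2\pi$ in every codimension. Ma, Wang and Wang conjectured in \cite{MWW} that only multiples of $4\pi$ occur. Willmore two-spheres have since been classified by Ma, Pedit and Wang \cite{MPW}, but to our knowledge the conjecture has remained open. Our proof does not use the classification.

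\subsection{Main results}

\subsubsection{The setting}
Let $G/K$ be a semisimple symmetric space with $\g=\kk\oplus\p$ and compact dual $U/K_U$. It need not be inner. Section 2 fixes the matrix model. The conjugation $\rho$ of $\g^\C$ with respect to $\g$ defines a Hermitian form
\[q(X)=-\tr(X\,\rho X),\qquad X\in\p^\C,\]
which is positive on compact directions. The energy density of a map $f$ into $G/K$ is $e(f)=q(\alpha'_\p(\partial_z))$, where $\alpha$ is the Maurer--Cartan form of a frame. The energy is $E(f)=\int e(f)\frac i2dz\wedge d\zb$. We use the same notation for $U/K_U$.

Throughout, $M$ is a connected Riemann surface with base point $p_0$, and $h:M\to U/K_U$ is harmonic with $h(p_0)=eK_U$. We assume that $h$ has \emph{trivial monodromy}: its extended frame descends to $M$ modulo $K_U$. This is automatic if $M$ is simply connected. We write $f$ for the non-compact dual of $h$.

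\subsubsection{Statement of the results}

\begin{theorem}\label{A}
There is a real analytic function $\tau:M\to\R$ with $\tau(p_0)=1$ and the following properties. Let $M_0$ be the component of $\{\tau\ne0\}$ containing $p_0$, and put $Z=M\setminus M_0$.
\begin{enumerate}
\item The dual $f$ is defined on all of $M_0$. It has no harmonic continuation to any point of $\partial M_0$.
\item On $M_0$ one has
\begin{equation}\label{main}
(\log\tau)_{z\zb}=e(f)-e(h).
\end{equation}
\item If $e(f)\ge0$, then $Z$ is discrete and $e(f)$ is locally integrable on $M$. If in addition $M$ is compact, then
\begin{equation}\label{loss}
E(f)=E(h)-\frac\pi2\sum_{p\in Z}\ord_p\tau .
\end{equation}
\end{enumerate}
\end{theorem}

Formula \eqref{main} refines Burstall's observation. The function $\tau$ is a Fredholm determinant in the spirit of Segal and Wilson \cite{SW}.

Let $\CC\subset\p^\C$ be the set of highest weight vectors, that is, of non-zero vectors whose line is stable under some Borel subgroup of $K^\C$. We call $G/K$
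\begin{itemize}
\item \emph{hyperbolic} if $q(X)<0$ for some $X\in\CC$;
\item \emph{parabolic} if $q\ge0$ on $\CC$ and $q$ vanishes on a whole $K^\C$-orbit in $\CC$;
\item \emph{elliptic} in all other cases.
\end{itemize}
For example, the hyperbolic plane is hyperbolic and the de Sitter plane is parabolic. The group $\Gamma_+$ of positive loops acts on the maps $h$ by dressing, $h\mapsto\gamma\#h$. ``Generic'' means ``in a residual subset of $\Gamma_+$'', so generic $\gamma$ exist arbitrarily close to $I$.

\begin{theorem}\label{B}\
\begin{enumerate}
\item If $G/K$ is hyperbolic, there is a harmonic two-sphere $h$ such that, for all $\gamma$ near $I$, the maximal domain of the dual of $\gamma\#h$ is a disk bounded by a circle.
\item If $G/K$ is parabolic, then for every $h$ and generic $\gamma$ the dual of $\gamma\#h$ is defined off a discrete set. There is a harmonic two-sphere for which this set is non-empty for all $\gamma$.
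\item If $G/K$ is elliptic, then for every $h$ and generic $\gamma$ the dual of $\gamma\#h$ is defined on all of $M$.
\end{enumerate}
\end{theorem}

For the target of the conformal Gauss map, $\alpha'_\p(\partial_z)$ is determined by a $4\times n$ block $B_1$. Following \cite{DW1}, we call a harmonic map \emph{strongly conformal} if $B_1^tI_{1,3}B_1=0$. This condition holds for $h$ if and only if it holds for $f$, or for the potential.

A \emph{branched Willmore immersion} is a $W^{2,2}_{loc}$ map which is a conformal Willmore immersion off a discrete set. Near each exceptional point its second fundamental form is required to be square integrable, with $|dy|$ comparable to $|z|^m$ for an integer $m\ge0$.

\begin{theorem}\label{C}
Let $G/K=SO^+(1,n+3)/SO^+(1,3)\times SO(n)$, $n\ge1$.
\begin{enumerate}
\item $G/K$ is elliptic.
\item If $h$ is strongly conformal, then $Z$ is discrete.
\item Assume moreover that $h$ is non-constant and that, on some non-empty connected open subset of $M_0$, the map $f$ is up to orientation the conformal Gauss map of a conformal immersion $y$. Then $y$ extends to a branched Willmore immersion $y:M\to S^{n+2}$.
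\end{enumerate}
\end{theorem}

By \cite[\S3.2]{DW1}, an immersion $y$ as in (3) exists whenever $f$ contains no constant lightlike vector. Part (2) is sharp: $Z$ can be non-empty, and for $n\geq2$ it can contain curves if strong conformality is dropped (Section 5.3).

\begin{theorem}\label{D}
If $M$ is compact in Theorem \ref{C}(3), then
\[\mathcal W(y):=\int_M(|\vec H|^2+1)\,dA\]
is a positive integer multiple of $4\pi$.
\end{theorem}

\begin{corollary}\label{E}
For every Willmore immersion $y:S^2\to S^{n+2}$, the Willmore functional $\int(|\vec H|^2-K_y+1)\,dA$ is an integer multiple of $4\pi$. Here $K_y$ is the Gauss curvature.
\end{corollary}

All non-negative multiples occur in $S^4$ \cite{Mo}, so this determines the set of values for every $n\ge2$. Theorem \ref{D} allows any genus and allows singularities of the conformal Gauss map. It makes no claim about branched surfaces whose associated family has non-trivial monodromy.

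\subsection{Organization of the paper}
Section 2 recalls the loop group description of harmonic maps. Sections 3 and 4 prove Theorems \ref{A} and \ref{B}. Section 5 treats Willmore surfaces and gives examples, and Section 6 proves the quantization. Appendix A proves the facts on Iwasawa cells that we use, and Appendix B contains two elementary lemmas.

\section{Loop group theory for harmonic maps}

In this section we describe $f$ and $h$ as two projections of one holomorphic curve.

\subsection{Symmetric spaces and loop groups}
Let $U\subset U(N)$ be compact, connected and semisimple, with complexification $G^\C\subset GL(N,\C)$. Let $S,J\in U(N)$ be commuting involutions normalizing $U$. Put
\[\sigma(g)=SgS,\qquad\theta(g)=(g^*)^{-1},\qquad\rho(g)=J\theta(g)J.\]
Let $G$ and $K^\C$ be the identity components of the fixed groups of $\rho$ and $\sigma$ in $G^\C$. Put $K=G\cap K^\C$ and $K_U=U\cap K^\C$. We assume $[\p,\p]=\kk$, which says that $G$ acts almost effectively.

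Up to coverings, every such semisimple symmetric space has this form: use the adjoint representation and a Cartan involution commuting with $\sigma$. Semisimplicity implies that no non-zero element of $\p^\C$ commutes with $\kk$. In particular $[\kk,\p]=\p$.

All loops have entries in the Wiener algebra, and $\rho,\theta$ act on them pointwise. Let $\Gamma$ be the identity component of
\[\Lambda G^\C_\sigma=\{g:S^1\to G^\C\mid g(-\lambda)=\sigma g(\lambda)\}.\]
Let $\Gamma_G,\Gamma_U\subset\Gamma$ consist of the loops with values in $G$ and $U$. Let $\Gamma_+$ be the connected group of twisted loops which extend holomorphically to $|\lambda|<1$ with $\gamma(0)\in K^\C$. Then $\XX=\Gamma/\Gamma_+$ is a complex Banach manifold with base point $o$.

The group $\Gamma_U$ is transitive on $\XX$ \cite{DPW}. The orbit $\Omega=\Gamma_G\cdot o$ is open; it is the big Iwasawa cell. The stabilizers of $o$ in these two groups are $K_U$ and $K$. So evaluation at $\lambda=1$ defines maps
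\[\pi_U:\XX\to U/K_U,\qquad\pi_G:\Omega\to G/K.\]

\subsection{Harmonic maps as horizontal curves}
A holomorphic map $\phi:M\to\XX$ is \emph{horizontal} if its local lifts $g$ satisfy
\[g^{-1}g_z\in\lambda^{-1}B+\Lie\Gamma_+,\qquad B\in\p^\C.\]
Replacing $g$ by $g\gamma$, with $\gamma\in\Gamma_+$, replaces $B$ by $\Ad(\gamma(0))^{-1}B$. For a lift $F$ in $\Gamma_G$, reality forces
\begin{equation}\label{MC}
F^{-1}dF=(\lambda^{-1}B+A)\,dz+(\lambda\,\rho B+\rho A)\,d\zb,\qquad A\in\kk^\C .
\end{equation}
Thus $F$ is an extended frame and $\pi_G\circ\phi$ is harmonic, with energy density $q(B)$. Conversely, a harmonic map from a simply connected surface into $G/K$ is the projection of a horizontal curve in $\Omega$, obtained by integrating \eqref{MC} \cite{DPW}. The same holds for $U$, with $\theta$ in place of $\rho$.

Trivial monodromy means that $h=\pi_U\circ\phi$ for a horizontal curve $\phi:M\to\XX$ with $\phi(p_0)=o$. The normalized potential depends only on $\phi$. The dual of $h$ is $f=\pi_G\circ\phi$, and $\gamma\#h=\pi_U\circ(\gamma\phi)$.

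\subsection{Iwasawa cells}
We use the Birkhoff decomposition in the untwisted loop group \cite{PS,BD}. Every $\Xi\in\Lambda G^\C$ is a product $\Xi_-\lambda^\chi\Xi_+$, where $\Xi_\pm\in\Lambda^\pm G^\C$ and $\lambda^\chi$ is a homomorphism $S^1\to G^\C$. For $g\in\Gamma$ we apply this to
\begin{equation}\label{Bir}
\Xi=\rho(g)^{-1}g=\Xi_-\lambda^\chi\Xi_+ .
\end{equation}

\begin{proposition}\label{orbits}\
\begin{enumerate}
\item $\Gamma_G$ has countably many orbits on $\XX$. Each is a real submanifold of finite codimension, and has a neighbourhood in which all other orbits have strictly smaller codimension.
\item If $\chi=0$ in \eqref{Bir}, the orbit of $g\cdot o$ is open.
\end{enumerate}
\end{proposition}

Such orbits have been classified in related settings \cite{Ke,Na,CY}. Appendix A gives a direct proof of what we need.

\section{A global duality theorem}

We compare two Hermitian forms on the subspaces which represent $\phi$ in the Grassmannian model \cite{PS}.

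\subsection{The function $\tau$}
Let $\HH=L^2(S^1,\C^N)$, and let $\Pi$ be the projection onto the space $\HH_+$ of non-negative Fourier modes. Put $W=g\HH_+$ for any local lift $g$ of $\phi$. For local lifts $F_U$ in $\Gamma_U$ and $F$ in $\Gamma_G$ put
\[\PP=F_U\Pi F_U^{-1},\qquad\EE=F\Pi F^{-1}.\]
Then $\PP$ is the orthogonal projection onto $W$ and is defined on $M$. The operator $\EE$ is the projection onto $W$ along $JW^\perp$ and is defined on $\phi^{-1}(\Omega)$.

By \eqref{MC} we have $\EE_z=F[\lambda^{-1}B,\Pi]F^{-1}$ and $\EE_\zb=F[\lambda\,\rho B,\Pi]F^{-1}$. The first commutator sends a constant $v$ to $\lambda^{-1}Bv$. The second sends $\lambda^{-1}v$ to $-(\rho B)v$. Both annihilate all other Fourier modes. Hence $\EE_z$ and $\EE_\zb$ have finite rank, and
\begin{equation}\label{proj}
\EE_z=(1-\EE)\EE_z\EE,\qquad\EE_\zb=\EE\EE_\zb(1-\EE),\qquad\tr(\EE_\zb\EE_z)=e(f).
\end{equation}
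The same formulas hold for $\PP$ and $e(h)$. Integrating $d\PP$ from $p_0$ shows that $\PP-\Pi$ is a real analytic function with values in the trace class.

Put $R=\PP J\PP+1-\PP$ and $R_0=R(p_0)$. These operators are self-adjoint, $R_0^2=1$, and $R-R_0$ is of trace class. Therefore
\[\tau=\det(R_0R)\]
is a real-valued, real analytic function on $M$ with $\tau(p_0)=1$.

\subsection{Proof of Theorem \ref{A}}
(1) Take $g=F_U$ in \eqref{Bir}, so that $\Xi=JF_U^*JF_U$. We have $\tau\ne0$ exactly when $\PP J\PP$ is invertible on $W$. Equivalently, the Toeplitz operator $T_\Xi=\Pi\Xi|_{\HH_+}$ is invertible. In the product $T_\Xi=T_{\Xi_-}T_{\lambda^\chi}T_{\Xi_+}$ the outer factors are invertible. So $\tau\ne0$ if and only if $\chi=0$.

If $\phi(p)\in\Omega$, then $\Xi=\rho(\gamma)^{-1}\gamma$ with $\gamma\in\Gamma_+$, and so $\tau(p)\ne0$. By Proposition \ref{orbits}(2), $\phi$ maps $\{\tau\ne0\}$ into a disjoint union of open orbits. Since $M_0$ is connected, $\phi(M_0)\subset\Omega$. Thus $f$ is defined on $M_0$.

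Suppose a harmonic map on a disk $D$ around $p\in\partial M_0$ agrees with $f$ on a non-empty open subset of $M_0$. Its horizontal curve lies in $\Omega$ and can be normalized to agree with $\phi$ on an open set, hence on $D$. Then $\tau(p)\ne0$, a contradiction.

(2) We have $R_z=\PP_zJ\PP+\PP J\PP_z-\PP_z$. The first and third terms map $W$ to $W^\perp$ and vanish on $W^\perp$, while $R^{-1}$ preserves both spaces. Since $R^{-1}\PP J=\EE$, this gives
\[(\log\tau)_z=\tr(R^{-1}R_z)=\tr(\EE\PP_z).\]
Differentiating $\EE\PP=\PP$ gives $(1-\EE)\PP_z=\EE_z\PP$. By \eqref{proj},
\[\tr(\EE_\zb\PP_z)=\tr(\EE_\zb\EE_z\PP)=\tr(\PP\EE_\zb\EE_z)=e(f).\]
Differentiating $\PP\PP_z=0$ and taking adjoints gives $\PP_{z\zb}\PP=-\PP_\zb\PP_z$. Since $\PP\EE=\EE$, and $\PP_\zb$ has range in $W$,
\[\tr(\EE\PP_{z\zb})=\tr(\EE\PP_{z\zb}\PP)=-\tr(\PP_\zb\PP_z)=-e(h).\]
The sum of the last two formulas is \eqref{main}.

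(3) Let $D$ be a relatively compact coordinate disk which meets $M_0$, and choose $C\ge e(h)$ on $D$. Define $v=\log\tau+C|z|^2$ on $D\cap M_0$, and $v=-\infty$ on $D\setminus M_0$. This function is upper semicontinuous, because $\tau=0$ on $\partial M_0$. By \eqref{main} it is subharmonic on $D\cap M_0$, hence on $D$.

So $D\setminus M_0$ is polar. It has empty interior and therefore equals $D\cap\{\tau=0\}$. A polar set contains no arc, so this real analytic set is discrete. It follows that $\overline{M_0}$ is open and closed, and that $Z$ is discrete.

Lemma \ref{flux}, applied to $\tau$, shows that $e(f)$ is integrable near each $p\in Z$. For compact $M$, that lemma and Stokes' theorem give $4(E(f)-E(h))=-2\pi\sum\ord_p\tau$. \hfill$\Box$

\section{The singular set after a generic dressing}

We test the Iwasawa cells with rational curves. The use of such curves is familiar from the theory of orbits on flag manifolds. Here Theorem \ref{A}(3) controls how they meet the boundary of $\Omega$.

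\subsection{Lines}

\begin{lemma}\label{lines}
For $X\in\CC$, the closure $L_X$ of $\{\exp(z\lambda^{-1}X)\cdot o\mid z\in\C\}$ is a horizontal rational curve, along which $B$ lies in $\C\Ad(K^\C)X$. Moreover:
\begin{enumerate}
\item $\gamma L_X=L_{\Ad(\gamma(0))X}$ for all $\gamma\in\Gamma_+$.
\item If $q(X)>0$, then $L_X\subset\Omega$.
\item If $q(X)<0$, the component of $L_X\cap\Omega$ containing $o$ is a round disk.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon$ be $\theta$ or $\rho$. Put $X'=-\epsilon X$ and $c=\tr(XX')$, and assume $c\ne0$. For $\epsilon=\theta$ we always have $c>0$; for $\epsilon=\rho$ we have $c=q(X)$.

The lines $\C X$ and $\C X'$ are stable under two Borel subgroups of $K^\C$, and these contain a common maximal torus. As $c\ne0$, the weights of $X$ and $X'$ are $\mu$ and $-\mu$. We have $\mu\ne0$, since a highest weight vector of weight zero commutes with $\kk$.

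Hence $[X,X']=c\,t_\mu$, where $t_\mu$ is dual to $\mu$ under the trace form and $\mu(t_\mu)>0$. So $\lambda^{-1}X$, $\lambda X'$ and $t_\mu$ span an $\epsilon$-stable copy of $\mathfrak{sl}(2,\C)$. Its real form is $\mathfrak{su}(2)$ if $c>0$ and $\mathfrak{su}(1,1)$ if $c<0$. The stabilizer of $o$ in the corresponding group $SL(2,\C)$ is a Borel subgroup. Thus the orbit of $o$ is a rational curve, and it equals $L_X$. The first assertion follows by homogeneity.

Take $\epsilon=\rho$. If $q(X)>0$, then $SU(2)$ maps into $\Gamma_G$ and is transitive on $L_X$, which gives (2). If $q(X)<0$, the $SU(1,1)$-orbit of $o$ is a disk in $\Omega$. On it $e(f)|dz|^2$ is a negative multiple of the Poincar\'e metric. So no boundary point of the disk lies in $\Omega$, which gives (3).

For (1), let $\mathfrak b\subset\kk^\C$ be a Borel subalgebra preserving $\C X$. Its nilradical annihilates $X$ and is therefore orthogonal to $[\p^\C,X]$. Hence $[\p^\C,X]\subset\mathfrak b$, and
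\[\mathfrak q=\C\lambda^{-1}X+\{x\in\Lie\Gamma_+\mid x(0)\in\mathfrak b\}\]
is a closed subalgebra. It contains the $\mathfrak{sl}(2,\C)$ constructed for $\epsilon=\theta$. The vector fields induced by $\mathfrak q$ are tangent to $L_X$ at $o$, and so everywhere by homogeneity. Therefore the connected group $\{\gamma\in\Gamma_+\mid\gamma(0)=I\}$ preserves $L_X$. For constant $\gamma$, (1) is clear.
\end{proof}

A \emph{line} is a curve $gL_X$ with $g\in\Gamma$ and $X\in\CC$. By (1) and the homogeneity of $L_X$, every line through a point $F\cdot o$, with $F\in\Gamma_G$, has the form $FL_{X'}$ with $X'\in\CC$.

\begin{proposition}\label{codim}
Every orbit other than $\Omega$ has codimension at least $2$ if $G/K$ is parabolic, and at least $3$ if $G/K$ is elliptic.
\end{proposition}

\begin{proof}
Since $q\ge0$ on $\CC$, Theorem \ref{A}(3) applies to each $L_X$. Hence:
\begin{equation}\label{star}
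\text{a line which meets $\Omega$ has only finitely many points outside $\Omega$.}
\end{equation}
The set $\CC$ spans $\p^\C$. Since $[\p,\p]=\kk$ and $[\kk,\p]=\p$, the sets $\lambda^{-1}\CC$ and $\Lie\Gamma_+$ generate a dense real subalgebra of $\Lie\Gamma$.

\emph{Step 1: $\Omega$ is dense.} By \eqref{star} and continuity, $g\cdot o\in\overline\Omega$ implies $gL_X\subset\overline\Omega$. So the preimage of $\overline\Omega$ in $\Gamma$ is invariant under right multiplication by $\Gamma_+$ and by $\exp(\lambda^{-1}\CC)$. By the Trotter product and commutator formulas, the closed subgroup generated by these sets is $\Gamma$. Hence $\overline\Omega=\XX$.

\emph{Step 2: a line meeting two orbits.} Let $\OO\ne\Omega$ be an orbit of least codimension $r$. By Step 1, $r\ge1$. By Proposition \ref{orbits}, $\OO$ has a neighbourhood contained in $\OO\cup\Omega$.

Suppose no line meets both $\OO$ and $\Omega$. Then the left invariant vector fields given by $\lambda^{-1}\CC$ and $\Lie\Gamma_+$ are tangent to the preimage of $\OO$ in $\Gamma$. So are their sums and brackets. These are dense in $\Lie\Gamma$, which contradicts $r\ge1$. Hence some line $L$ meets both orbits.

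\emph{Step 3: a dimension count.} The set
\[\Sigma=\{(g,x)\in\Gamma\times L\mid gx\in\OO,\ gL\cap\Omega\ne\emptyset\}\]
is a non-empty submanifold of codimension $r$. Its projection $\pi$ to $\Gamma$ is Fredholm of index $2-r$, and has finite fibres by \eqref{star}. On the open subset where $\dim\ker d\pi$ is minimal, the constant rank theorem shows that the fibres are manifolds of that dimension. So $d\pi$ is injective there, and $r\ge2$. If $r=2$, then $\pi$ is a local diffeomorphism there, and $\pi(\Sigma)$ has an interior point $g$.

Suppose that $G/K$ is elliptic and $r=2$. Write $gL=FL_X$ with $F\in\Gamma_G$. The function $k\mapsto q(\Ad(k)X)$ on $K^\C$ is analytic, non-negative and not identically zero. Hence it is positive at points $k$ arbitrarily close to $I$. For such $k$ we have $FkF^{-1}gL\subset\Omega$ by Lemma \ref{lines}(2). But $FkF^{-1}g\in\pi(\Sigma)$, so this line meets $\OO$. This contradiction gives $r\ge3$.
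\end{proof}

\subsection{Proof of Theorem \ref{B}}
For (1), take $\phi=L_X$ with $q(X)<0$, and apply Lemma \ref{lines}(1) and (3).

Now let $G/K$ be parabolic or elliptic. Since $\Lie\Gamma=\Lie\Gamma_G+\Lie\Gamma_+$, the map
\[\Gamma_+\times M\to\XX,\qquad(\gamma,p)\mapsto\gamma\phi(p),\]
is transversal to every orbit. There are countably many orbits, each of finite codimension. By the parametric transversality theorem \cite{AR}, $\gamma\phi$ is transversal to all of them for generic $\gamma$.

In the elliptic case, Proposition \ref{codim} then gives $\gamma\phi(M)\subset\Omega$. In the parabolic case, the complement of $(\gamma\phi)^{-1}(\Omega)$ is closed and countable. It does not disconnect $M$, so it equals both $Z$ and $\{\tau=0\}$. A countable real analytic set is discrete.

Finally, let $q$ vanish on the orbit of $X\in\CC$, and take $\phi=L_X$. For every $\gamma$, the dual of $\gamma\#h$ has zero energy density, whereas $E(\gamma\#h)>0$. So $Z\ne\emptyset$ by \eqref{loss}. \hfill$\Box$

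\section{Application to Willmore surfaces}

In this section we prove Theorem \ref{C} and show that it is sharp.

\subsection{The conformal Gauss map}
Let $N=n+4$, $J=I_{1,n+3}$ and $S=\operatorname{diag}(I_4,-I_n)$. Let $G^\C$ be the special orthogonal group of $\langle v,w\rangle=v^tJw$, and let $U=G^\C\cap U(N)$. Then $\rho$ is complex conjugation. If $v_1,\dots,v_n\in\C^4$ are the columns of $B_1$, then
\begin{equation}\label{qB}
B=\begin{pmatrix}0&B_1\\-B_1^tI_{1,3}&0\end{pmatrix},\qquad q(B)=2\sum_j\langle v_j,\bar v_j\rangle .
\end{equation}
Each of the two diagonal blocks of $-\bar BB$ has trace $q(B)/2$.

If $v=a+ib$ is null, then $a$ and $b$ are orthogonal and have equal squares. In Lorentz signature they cannot both be timelike. Hence
\begin{equation}\label{null}
\langle v,v\rangle=0\quad\Longrightarrow\quad\langle v,\bar v\rangle\ge0 .
\end{equation}

We recall the following from \cite[\S2]{DW1}. Let $y$ be a conformal immersion with metric $e^{2\omega}|dz|^2$ and canonical lift $Y=e^{-\omega}(1,y)$. Its conformal Gauss map $f$ is the Lorentzian $4$-space $V$ spanned by $Y$, $\operatorname{Re}Y_z$, $\operatorname{Im}Y_z$ and $Y_{z\zb}$. It is harmonic exactly when $y$ is Willmore. One has
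\begin{equation}\label{str}
\langle Y_z,Y_\zb\rangle=\tfrac12,\qquad Y_{\zb\zb}\in\C Y+V^\perp_\C .
\end{equation}
The columns of $B_1$, viewed in $V_\C$, lie in the null plane spanned by $Y$ and $Y_\zb$. Finally $e(f)=(|\vec H|^2+1-K_y)e^{2\omega}$. With $\Delta=4\partial_z\partial_\zb$ this reads
\begin{equation}\label{Gauss}
(|\vec H|^2+1)e^{2\omega}=e(f)-\Delta\omega .
\end{equation}

\subsection{Proof of Theorem \ref{C}}
A highest weight vector has the form $B_1=vw^t$ with $v$ null, and then $q(B)=2\langle v,\bar v\rangle|w|^2$. This is non-negative by \eqref{null}. It does not vanish on a whole orbit, because $SO(4,\C)$ is transitive on non-zero null vectors. This proves (1).

If $h$ is strongly conformal, all $v_j$ are null. Then $e(f)\ge0$, and (2) follows from Theorem \ref{A}(3). We prove (3) in three steps.

\emph{Step 1: a null plane bundle on $M$.} The space $\HH^{ev}=\{v\in\HH\mid v(-\lambda)=Sv(\lambda)\}$ is preserved by $\Gamma$. Put
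\[\mathcal V=(W\cap\HH^{ev})/(\lambda W\cap\HH^{ev}).\]
This is a holomorphic bundle of rank four on all of $M$. A lift $g$ trivializes it by $v\mapsto[gv]$, $v\in\C^4$, and the structure group is $SO(4,\C)$. For a holomorphic lift, $B_1$ is holomorphic. Its columns therefore generate a holomorphic isotropic subbundle $\ell_0\subset\mathcal V$ of rank one or two.

Over $M_0$, every $b\in W\cap\HH^{ev}$ is congruent to
\begin{equation}\label{hat}
\hat b=(1-\lambda\EE\lambda^{-1})\,b\in F\C^4 .
\end{equation}
The map $[b]\mapsto\hat b(1)$ identifies $\mathcal V$ with $V_\C$, where $V$ is the subspace given by $f$. The operator $\bar\partial$ of $\mathcal V$ becomes the $V$-component of $\partial_\zb$.

Where $y$ is given, the null plane $\operatorname{span}(Y,Y_\zb)$ contains $\ell_0$. A null line in $\C^4$ lies in exactly one null plane of each of the two families, and this plane depends holomorphically on the line. So, for either rank of $\ell_0$, $\operatorname{span}(Y,Y_\zb)$ extends to a holomorphic null plane bundle $\ell\subset\mathcal V$ over $M$.

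\emph{Step 2: extension to $M_0$.} The Hermitian form on $\ell$ is semi-definite by \eqref{null}. It is not definite, since otherwise $V_\C=\ell\oplus\bar\ell$ would be definite. Its radical $\ell\cap\bar\ell$ is real and isotropic, and so it is a real null line. This line defines a real analytic extension $y:M_0\to S^{n+2}$.

Put $Y_1=(1,y)$. The relations $(Y_1)_\zb\in\ell$ and $(Y_1)_{z\zb}\in V$ persist by analyticity. Thus $y$ is weakly conformal. Where it is immersed, it has conformal Gauss map $f$ up to orientation and is Willmore.

Locally, let $\nu$ span the vectors of $\bar\ell$ with vanishing zeroth component, and write $(Y_1)_z=\varphi\nu$. Then $\langle\nu,\bar\nu\rangle>0$. Conformality gives $\bar\varphi\,\langle(\varphi\nu)_\zb,\bar\nu\rangle=0$, so $\varphi_\zb=c\varphi$ with $c$ smooth. Hence $\varphi$ is holomorphic up to a nowhere vanishing smooth factor. The zeros of $dy$ in $M_0$ are therefore isolated. They are branch points of the required kind, since $\Delta\omega$ in \eqref{Gauss} is bounded near them.

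\emph{Step 3: extension across $p\in Z$.} With $g=F_U$ in \eqref{Bir} we have $\EE=F_UT_\Xi^{-1}\Pi\,\rho(F_U)^{-1}$. On the positive part of the Wiener space, $T_\Xi$ is an analytic family of Fredholm operators of index zero. It is invertible on a punctured disk around $p$. By reduction to finite dimensions and Cramer's rule, there is an analytic function $\delta$, vanishing only at $p$, such that $\delta\EE$ is analytic across $p$ as an operator on the Wiener space.

By \eqref{hat}, on the punctured disk $\ell\subset\C^N$ has a frame $\beta_1,\beta_2$ whose entries are analytic across $p$. The matrix $(\langle\beta_j,\bar\beta_l\rangle)$ has rank one there. If $(a_{jl})$ is its adjugate, then
\[Q=\sum_{j,l}a_{lj}\,\beta_j\bar\beta_l^{\,t}\]
is analytic across $p$. Away from $p$ it is a non-zero real multiple of $Y_1Y_1^t$. Therefore $y_i=Q_{i0}/Q_{00}$, and $e^{2\omega}=a/Q_{00}^4$ with $a$ analytic across $p$. The zero set of $a$ contains no arc, by Step 2. So $a$ has no zeros on a smaller punctured disk.

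By \eqref{Gauss}, $\Delta\log e^{-2\omega}\ge-2e(f)$, and $e(f)$ is integrable by Theorem \ref{A}(3). Lemma \ref{flux} shows that $\Delta\omega$ is integrable near $p$, and hence so is $(|\vec H|^2+1)e^{2\omega}$. The second fundamental form $\mathbf A$ of $y$ in $\R^{n+3}$ satisfies
\[|\mathbf A|^2e^{2\omega}=2(|\vec H|^2+1)e^{2\omega}+2e(f).\]
So $y$ has finite area and $\int|\mathbf A|^2dA<\infty$ near $p$. By \cite[Theorem 3.1]{KL}, a conformal immersion of a punctured disk with these two properties extends as a $W^{2,2}$ map, with $\omega-m\log|z|$ bounded for an integer $m\ge0$. \hfill$\Box$

\subsection{Consequences and examples}

\begin{corollary}\label{pot}
Let $\xi=\sum_{j\ge-1}\lambda^j\xi_j\,dz$ be a holomorphic potential on a simply connected domain, with $\xi_{-1}$ of the form \eqref{qB} and $B_1^tI_{1,3}B_1=0$. Then the solution of $dC=C\xi$, $C(p_0)=I$, lies in $\Gamma_G\Gamma_+$ off a discrete set. If the domain is $\C$ and $\xi=D\,dz$ with a constant $D\in\Lie\Gamma_G$, this set is empty.
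\end{corollary}

\begin{proof}
Apply Theorem \ref{C}(2) to $\phi=C\cdot o$. In the second case $\phi(z+t)=e^{tD}\phi(z)$ for real $t$. So the discrete set $Z$ is invariant under real translations, and must be empty.
\end{proof}

The constant potentials in Corollary \ref{pot} are those of the translationally equivariant Willmore surfaces, which are studied on strips in \cite{DW3}.

\begin{example}
The set $Z$ can be non-empty. Let $x=\operatorname{Re}\Phi:\C\to\R^3$ be Enneper's surface, with conformal Gauss map $f$. The surfaces $\operatorname{Re}(\lambda^{-1}\Phi)$ have the same metric and Schwarzian as $x$, and their Hopf differentials are multiplied by $\lambda^{-1}$. Their canonical frames \cite[Proposition 2.2]{DW1}, normalized at $0$, thus form an extended frame of $f$. It is a Laurent polynomial in $\lambda$ with coefficients rational in $z,\zb$.

Hence $W$ is a rational holomorphic curve in a finite-dimensional Grassmannian. By \eqref{proj}, $E(h)$ is a constant multiple of its area and is finite. So $h$ extends to $S^2$ \cite{SU}. The tangent planes of $x$ leave every compact set along the real axis, so $f$ does not extend. Thus $Z=\{\infty\}$.
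\end{example}

\begin{example}
For $n\ge2$, the space $G/K$ contains a totally geodesic hyperbolic plane $SO^+(1,2)/SO(2)$. Let $h$ be the identity map of its compact dual $S^2$. Then $f$ is the identification of a hemisphere with the hyperbolic plane, and $M_0$ is this hemisphere. So Theorem \ref{C}(2) needs strong conformality, and Theorem \ref{B}(3) needs the dressing.
\end{example}

\section{Quantization of the Willmore energy}

Now let $M$ be compact. We express $\mathcal W(y)$ through the degree of a holomorphic bundle of maximal isotropic subspaces.

\subsection{Reduction to finite dimensions}
The following lemma and its proof are due to Uhlenbeck \cite{Uh}.

\begin{lemma}\label{finite}
There is an integer $k$ with $\lambda^k\HH_+\subset W\subset\lambda^{-k}\HH_+$ on $M$.
\end{lemma}

\begin{proof}
The map $\Psi=F_U(\lambda)F_U(1)^{-1}$ is defined on $M$, with $\Psi(p_0)=I$ and $W=\Psi\HH_+$. It satisfies
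\[\Psi_z=(\lambda^{-1}-1)\Psi A',\qquad\Psi_\zb=(\lambda-1)\Psi A'',\]
where $A',A''$ are independent of $\lambda$ and $A'_\zb=[A'',A']$. Hence $\Psi_{z\zb}+\Psi_\zb A'+\Psi_zA''=0$.

All Fourier coefficients of $\Psi$ solve this elliptic equation, so they span a finite-dimensional space of real analytic functions. By the first order equations, the coefficient of $\lambda^j$ vanishes at $p_0$ to order at least $|j|$. So only finitely many coefficients are non-zero. The same then holds for $\Psi^{-1}=\Psi^*$.
\end{proof}

Let $\HH^{(k)}\subset\HH^{ev}$ consist of the Laurent polynomials with exponents in $[-k,k]$. It carries the conjugation $v\mapsto\bar v$ and the non-degenerate bilinear form $(v,w)$ given by the mean of $\langle v,w\rangle$ over $S^1$. By Lemma \ref{finite}, $\II=\lambda W\cap\HH^{(k)}$ is a holomorphic isotropic subbundle with
\[\II^\perp=W\cap\HH^{(k)},\qquad\II^\perp/\II=\mathcal V.\]
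Let $\LL\subset\II^\perp$ be the preimage of $\ell$. It is a holomorphic bundle of maximal isotropic subspaces of $\HH^{(k)}$. Let $m$ be its rank.

\begin{lemma}\label{even}
The degree of $\LL$ is even.
\end{lemma}

\begin{proof}
Choose a real form of $\HH^{(k)}$ on which $(\cdot,\cdot)$ is positive definite. Taking real parts is injective on isotropic subspaces. By dimension, it is then an isomorphism of $\LL$ onto a trivial real bundle. So $c_1(\LL)\equiv w_2(\LL)=0\pmod 2$.
\end{proof}

Over $M_0$ we have $F\C^4=W\cap\overline W\cap\HH^{ev}\subset\HH^{(k)}$. The splitting $\II^\perp=\II\oplus F\C^4$ is orthogonal for the Hermitian form $(v,\bar w)$, which is non-degenerate on both summands. In particular $\LL\cap\bar\LL$ is a line, spanned by the element of $F\C^4$ with value $(1,y)$ at $\lambda=1$.

\begin{lemma}\label{curv}
The Gram matrix $\mathcal G_\II$ of the Hermitian form in a holomorphic frame of $\II$ satisfies $\Delta\log|\det\mathcal G_\II|=2e(f)$ on $M_0$.
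\end{lemma}

\begin{proof}
Let $\EE'$ be the projection onto $\II$ which is orthogonal for the Hermitian form. The usual curvature formula is $(\log|\det\mathcal G_\II|)_{z\zb}=\tr(\EE'_\zb\EE'_z)$. Up to a constant operator, $\EE'$ is the restriction of $\lambda\EE\lambda^{-1}$ to $\HH^{ev}$. The modes $\lambda v$ in $\HH^{ev}$ are those with $v\in\C^n$. So the computation leading to \eqref{proj} gives $\tr(\EE'_\zb\EE'_z)=-\tr(\bar BB|_{\C^n})=e(f)/2$.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
For a frame $b_1,\dots,b_m$ of $\LL$ put
\[\mathcal G_{jl}=(b_j,\bar b_l),\qquad\Theta=\sum_{j,l}(\adj\mathcal G)_{lj}\,b_j\otimes\bar b_l .\]
A change of frame with determinant $\delta$ multiplies $\Theta$ by $|\delta|^2$. Over $M_0$ the matrix $\mathcal G$ has corank one. So $\Theta$ is a non-zero real multiple of the square of a real generator of $\LL\cap\bar\LL$.

Let $\varepsilon(v)$ be the zeroth component of $v(1)$. For a holomorphic frame define
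\[u=|(\varepsilon\otimes\varepsilon)\Theta|^{1/2}.\]
Then $u>0$ on $M_0$, and $\|b_1\wedge\dots\wedge b_m\|=u$ defines a Hermitian metric on $\det\LL$ over $M_0$.

\emph{The curvature of this metric.} Near an immersed point, take a holomorphic frame of $\II$ and complete it by the elements $\hat Y,\hat Y'\in F\C^4$ with values $Y,Y_\zb$ at $\lambda=1$. By \eqref{str}, the exterior product of this frame is a holomorphic section of $\det\LL$. Its Gram matrix is $\mathcal G_\II\oplus\operatorname{diag}(0,\frac12)$, so its tensor $\Theta$ equals $\frac12\det\mathcal G_\II\;\hat Y\otimes\hat Y$. Since $\varepsilon(\hat Y)=e^{-\omega}$, we get
\[u=|\delta|\,|\det\mathcal G_\II|^{1/2}e^{-\omega}\]
with $\delta$ holomorphic and nowhere zero. Lemma \ref{curv} and \eqref{Gauss} give
\begin{equation}\label{logu}
\Delta\log u=e(f)-\Delta\omega=(|\vec H|^2+1)e^{2\omega}.
\end{equation}

\emph{The metric near $p\in Z$.} By Lemma \ref{Pf}, applied to $\LL$ and $\bar\LL$, we have $\Theta=\Upsilon\otimes\Upsilon$ with $\Upsilon$ real analytic across $p$. The function $\varepsilon(\Upsilon)^2$ is real and non-zero on a punctured disk. So $\varepsilon(\Upsilon)$ has constant argument there, and $u=|\varepsilon(\Upsilon)|$ is real analytic across $p$. Since $u\ge0$, its order $\ord_pu$ is even.

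By \eqref{logu}, Lemma \ref{flux} and the Chern--Weil formula,
\begin{equation}\label{degree}
\mathcal W(y)=-2\pi\deg\LL-2\pi\sum_{p\in Z}\ord_pu .
\end{equation}
All the integers on the right are even, and $\mathcal W(y)>0$. \hfill$\Box$

\subsection{Proof of Corollary \ref{E}}
A totally umbilical immersion has Willmore functional $0$. Otherwise the conformal Gauss map $f$ is non-constant. After a M\"obius transformation we may assume $f(p_0)=eK$. Since $S^2$ is simply connected, $f=\pi_G\circ\phi$ for a horizontal curve $\phi:S^2\to\Omega$ with $\phi(p_0)=o$.

Theorem \ref{D} applies to $h=\pi_U\circ\phi$, with $Z=\emptyset$. By the Gauss--Bonnet theorem, the Willmore functional equals $\mathcal W(y)-4\pi$. \hfill$\Box$

\section{Appendix A: Proof of Proposition \ref{orbits}}

It suffices to treat the double cosets $\Gamma_Gg\Gamma_+$ in $\Gamma$. Write $\operatorname{Im}x=(x-\rho x)/2i$, and consider the real linear operator
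\[A_g:\Lie\Gamma_+\to\Lie\Gamma_G,\qquad x\mapsto\operatorname{Im}(\Ad(g)x).\]
Its cokernel is the normal space at $g$ to the double coset. Let $c(g)$ be the dimension of this space.

\emph{Kernel and cokernel.} In \eqref{Bir}, let $\g_d\subset\g^\C$ be the subspace on which $\Ad(\lambda^{-\chi})$ acts as $\lambda^d$. Put $a=g\Xi_+^{-1}$, so that $\rho(g)=a\lambda^{-\chi}\Xi_-^{-1}$. In the untwisted loop algebra, the space $\aaa=\Ad(g)\Lambda^+\g^\C$ satisfies
\[\aaa=\Ad(a)\sum_{j\ge0}\lambda^j\g^\C,\qquad\rho\aaa=\Ad(a)\sum_{j\le d}\lambda^j\g_d .\]
Thus $\aaa\cap\rho\aaa$ is finite-dimensional, and $\aaa+\rho\aaa$ is closed and of finite codimension. Under the pairing $\int_{S^1}\tr(x\xi)$, the annihilator of $\aaa+\rho\aaa$ is
\[\lambda\aaa\cap\rho(\lambda\aaa)=\Ad(a)\sum_{0<j<d}\lambda^j\g_d .\]
All these spaces are stable under the twisting $x(\lambda)\mapsto\sigma x(-\lambda)$. So $A_g$ is Fredholm. Its kernel is identified by $\Ad(g)$ with $\mathcal S$, and its cokernel is dual to $\mathcal R$, where
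\[\mathcal S=\aaa\cap\Lie\Gamma_G,\qquad\mathcal R=\lambda\aaa\cap\Lie\Gamma_G .\]
If $\chi=0$, then $\mathcal R=0$ and the double coset is open. This proves (2).

\emph{A grading element.} The values at $\lambda\in S^1$ of the elements of $\lambda^d\aaa\cap\rho\aaa$ form the space
\[\mathfrak f_d(\lambda)=\Ad(a(\lambda))\sum_{d'\ge d}\g_{d'} .\]
The first description shows that $\rho\mathfrak f_d(\lambda)=\mathfrak f_d(\lambda)$ and $\sigma\mathfrak f_d(\lambda)=\mathfrak f_d(-\lambda)$. The loop $-\Ad(a)\chi$ lies in $\aaa\cap\rho\aaa$. It preserves this filtration and acts on $\mathfrak f_d/\mathfrak f_{d+1}$ as multiplication by $d$.

Averaging over $\rho$ and the twisting gives an element $\eta\in\mathcal S$ with the same property. The elements of $\mathcal R$ take values in $\mathfrak f_2$. Hence $\operatorname{ad}\eta$ is injective on $\mathcal R$.

\emph{Local structure.} Lyapunov--Schmidt reduction gives, for $g'$ near $g$, a linear map $s(g'):\mathcal S\to\mathcal R^*$ whose cokernel is isomorphic to that of $A_{g'}$. It depends smoothly on $g'$, it vanishes at $g$, and its derivative at $g$ is induced by that of $A$. So $c(g')\le c(g)$, with equality exactly when $s(g')=0$.

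The derivative of $g'\mapsto s(g')\eta$ in the direction $xg$ is the functional
\[\xi\longmapsto\int_{S^1}\tr\big([\operatorname{Im}x,\eta]\,\xi\big)=\int_{S^1}\tr\big(\operatorname{Im}x\,[\eta,\xi]\big),\qquad\xi\in\mathcal R.\]
As $\operatorname{ad}\eta$ is injective on $\mathcal R$, this derivative is onto $\mathcal R^*$. Hence all $g'$ near $g$ with $c(g')=c(g)$ lie in a submanifold $\Sigma$ of codimension $c(g)$.

The map $(F,\gamma)\mapsto Fg\gamma$ sends a neighbourhood of the identity into $\Sigma$. Its derivative is onto $T_g\Sigma$, since the codimensions agree. Thus, near $g$, the double coset, the submanifold $\Sigma$ and the set $\{c=c(g)\}$ coincide. Each double coset is therefore a submanifold and is open in its level set of $c$. Since $\Gamma$ is separable, there are countably many. This proves (1). \hfill$\Box$

\section{Appendix B: Two lemmas}

\begin{lemma}\label{flux}
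Let $a,b$ be real analytic functions on a disk which do not vanish off $0$, and suppose $w=a/b>0$ off $0$. If $\Delta\log w$ is bounded below by an integrable function, then it is integrable near $0$, and
\[\lim_{r\to0}\int_{|z|=r}\partial_r\log w\;ds=2\pi(\ord_0a-\ord_0b).\]
\end{lemma}

\begin{proof}
Let $k=\ord_0a$. The function $r^{-k}a(re^{it})$ is analytic in $(r,t)$ and is not identically zero for $r=0$. By Weierstrass preparation in $t$, the integral $\int_0^{2\pi}\log|r^{-k}a(re^{it})|\,dt$ stays bounded as $r\to0$. The same applies to $b$. So the mean $\mu(r)$ of $\log w$ over $|z|=r$ satisfies
\[\mu(r)=(\ord_0a-\ord_0b)\log r+O(1).\]
The difference $2\pi(r_0\mu'(r_0)-r\mu'(r))$ is the integral of $\Delta\log w$ over $r<|z|<r_0$. By hypothesis it has a limit in $(-\infty,\infty]$ as $r\to0$. So $r\mu'(r)$ has a limit, which by l'H\^opital's rule is $\ord_0a-\ord_0b$. In particular the integral is finite.
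\end{proof}

The second lemma is a matrix form of a classical property of pure spinors \cite{Ch}.

\begin{lemma}\label{Pf}
Let $\LL,\LL'$ be real analytic families of maximal isotropic subspaces of a non-degenerate complex quadratic space of dimension $2m$, parametrized by a disk. Let $b_j,b'_j$ be analytic frames, and put $\mathcal G_{jl}=(b_j,b'_l)$. If $\dim(\LL\cap\LL')=1$ off $0$, then near $0$
\[\sum_{j,l}(\adj\mathcal G)_{lj}\,b_j\otimes b'_l=\Upsilon\otimes\Upsilon\]
for a real analytic vector-valued function $\Upsilon$.
\end{lemma}

\begin{proof}
A change of frames multiplies the left side by a nowhere vanishing analytic function, which has an analytic square root. So we may choose the frames.

We may also assume that $m$ is odd. Otherwise add a hyperbolic plane, and adjoin one of its null lines to $\LL$ and the other to $\LL'$. This does not change the left side, because $\det\mathcal G=0$.

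Now $\dim(\LL\cap\LL')\equiv m\pmod 2$ off $0$. So $\LL$ and $\LL'$ lie in the same family of maximal isotropic subspaces, also at $0$. The two families are irreducible, and hence some maximal isotropic subspace is transversal to both $\LL(0)$ and $\LL'(0)$. In adapted coordinates on $\C^m\oplus\C^m$ we may therefore take
\[b_j=(e_j,Ae_j),\qquad b'_j=(e_j,A'e_j),\]
with analytic skew-symmetric matrices $A,A'$.

Then $\mathcal G=A'-A$ is skew-symmetric of odd size. So $\adj\mathcal G=\varpi\varpi^t$ and $\mathcal G\varpi=0$, where $\varpi$ is the vector of signed principal Pfaffians of size $m-1$. The vector $\Upsilon=\sum\varpi_jb_j=\sum\varpi_jb'_j$ has the required property.
\end{proof}

\end{document}
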